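# The braided monoidal structure of 2-representations at a prime root of unity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Khovanov and Qi approached quantum groups at a prime root of unity by placing a $p$-differential on the Khovanov–Lauda–Rouquier algebras. We describe the binary maps between the resulting 2-representations symmetrically, as interacting lax and oplax structures. From this description we construct a monoidal $(\infty,2)$-category of $p$-DG 2-representations in every symmetric Kac–Moody type, and a braided monoidal one generated by the cyclotomic 2-representations. In particular, braid groups act coherently on the derived categories of $p$-DG Webster algebras with minuscule labels, categorifying the $R$-matrix at a root of unity.

## 1. Introduction

The programme of Crane and Frenkel for four-dimensional topology calls for a braided monoidal 2-category of 2-representations of a quantum group *at a root of unity* [CF, BaL]. For a prime $p$, Khovanov and Qi [KQ] supplied the categorified algebra (see also [EQ]). They equipped the Khovanov–Lauda–Rouquier (KLR) algebras with a derivation satisfying $\partial^p=0$. By hopfological algebra [Kh, Qi], Grothendieck groups then become modules over
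$$\mathbb O_p=\mathbb Z[q]/(1+q^2+\dots+q^{2p-2}).$$

The tensor product and its braiding have been missing. For $\mathfrak{sl}_2$, particular tensor products were categorified in [KQS, QS2]. Qi and Sussan [QS1] constructed a braid group action for the $p$-DG Webster algebra with one black strand, and there are actions on related homotopy categories [QSY, QS3]. We know of no such action on the derived categories for general weight spaces or other Lie algebras, and of no tensor product of arbitrary $p$-DG 2-representations.

Our aim is to construct both structures. We prove the following.

- In every symmetric Kac–Moody type, the $p$-DG 2-representations of the KLR category form a monoidal $(\infty,2)$-category (Theorem 5.4).
- The cyclotomic 2-representations lift to its Drinfeld centre. They generate a braided monoidal $(\infty,2)$-category, linear over Khovanov's categorification of $\mathbb O_p$, whose objects are the $p$-DG Webster algebras (Theorem 5.5).
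- For minuscule weights, the derived categories of these algebras categorify the tensor products over $\mathbb O_p$, and the braiding categorifies the $R$-matrix (Theorem 5.6).

The method comes from Bourke and Lobbia [BL]. They obtain a symmetry for Gray-categories by presenting a pseudo-transformation in *unbiased* form, as a lax and an oplax transformation that determine each other, and then combining closedness with a duality. Here, too, a binary map will be a lax structure in one variable interacting with an oplax structure in the other. Closedness gives the associator, and a duality exchanges the two structures. Webster's red strand carries both structures for the same variable, and this gives the braiding.

At generic $q$, the idea of letting the generators act on a tensor product by cones is due to Rouquier. His general construction is unpublished; see [MR, Mc, ER] for special cases. Webster [We] categorified tensor products of simple modules and their braiding at generic $q$, and [LMRSW] constructs a braided monoidal $(\infty,2)$-category from Soergel bimodules. Our cokernel construction is modelled on the exact sequence of Kang and Kashiwara [KK] (compare [Ve]). We give full proofs of the underlying constructions, since compatibility with $\partial$ depends on their explicit form.

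There are three limitations. Our 2-representations are those of the negative half of the quantum group. We compute Grothendieck groups only for minuscule weights. We do not treat duals or invariants of 4-manifolds.

Section 2 fixes the setting. Section 3 develops the unbiased description of binary maps and defines the tensor product. Section 4 constructs the associator and the braidings, whose axioms are checked in Section 5. The calculations with bases are in the appendix.

## 2. Background on $p$-DG 2-representations

### 2.1. The KLR category

Let $k$ be a field of characteristic $p$, and let $H=k[\partial]/(\partial^p)$ with $\partial$ primitive of degree $2$. Graded $H$-modules are the representations of the group scheme $G=\mathbb G_{a(1)}\rtimes\mathbb G_m$. A *$p$-DG category* is a category enriched in them. A morphism is *invariant* if it has degree $0$ and is killed by $\partial$. We write $q$ for the upward grading shift.

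Fix a symmetric generalised Cartan matrix $(c_{ij})_{i,j\in I}$. Let $\Lambda$ be a lattice with an integral symmetric form, containing fundamental weights and simple roots with $(\alpha_i,\alpha_j)=c_{ij}$. Put $\lambda_i=(\lambda,\alpha_i)$. Choose integers $h_{ij}\ge0$ with $h_{ij}+h_{ji}=-c_{ij}$ for $i\ne j$, and put $h_{ii}=-1$.

The KLR category $U$ [KL, Ro] is the monoidal category generated by objects $F_i$, dots $x\colon F_i\to F_i$ of degree $2$, and crossings $\tau\colon F_iF_j\to F_jF_i$ of degree $-c_{ij}$. Its relations are those of its faithful action on the spaces $k[x_1,\dots,x_n]e_{i_1\cdots i_n}$. Dots act by multiplication. Writing $s$ for the transposition, $\tau$ acts by $(x_1-x_2)^{-1}(s-1)$ if $i=j$ and by $(x_1-x_2)^{h_{ij}}s$ otherwise.

On these spaces put $\partial x_a=x_a^2$ and $\partial e_{i_1\cdots i_n}=\sum_{a<b}h_{i_ai_b}x_a\,e_{i_1\cdots i_n}$. Then $\partial^p=0$, and taking commutators gives
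$$\partial x=x^2,\qquad \partial\tau=-c_{ij}\,x_1\tau-\delta_{ij}.\tag{2.1}$$
In simply-laced type this is the differential of [KQ], up to reflection.

**Notation.** The symbols $X,Y,Z,C,D$ denote words in the $F_i$, while $F$ denotes a single letter and $1$ the empty word. We write $|X|$ for the sum of the roots of the letters of $X$, and $c_{Z,Y}\colon ZY\to YZ$ for the crossing of two blocks.

By the basis theorem [KL, Ro], $U(X,X')$ is a free module over the dots on elements $\tau_w$, one for each permutation $w$ taking $X$ to $X'$. Sliding a dot through $\tau_w$ produces corrections with one crossing deleted. A braid move produces corrections with three deleted. Hence every Bruhat-lower set of permutations spans a well-defined subspace. We call a map *triangular* if it sends basis elements to distinct basis elements plus lower terms.

A morphism $g$ with a distinguished strand has *type $n$* if it has degree $n$ and $\partial g=nxg$, where $x$ is the dot on that strand. The *twist* $F\langle n\rangle$ is a copy of $F$ with an isomorphism $F\to F\langle n\rangle$ of type $n$. Twisting the source of $g$ by $m$ and its target by $n$ adds $n-m$ to its type.

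### 2.2. 2-representations

Let $\mathbf C$ be the $\infty$-category of small idempotent complete stable $k$-linear $\infty$-categories with an action of $G$. It is the limit of the corresponding $\infty$-categories over the rings $\mathcal O(G^n)$. It is presentably symmetric monoidal, with product $\boxtimes$. Forgetting the action is conservative, symmetric monoidal and colimit-preserving, so equivalences can be detected without $\partial$ or the grading.

A $p$-DG category $\mathsf A$ gives $\operatorname{Perf}\mathsf A\in\mathbf C$. A map $\operatorname{Perf}\mathsf A\to\operatorname{Perf}\mathsf B$ is given by its *kernel*, an equivariant complex of bimodules that is perfect over $\mathsf B$. The differential of this complex is separate from $\partial$. We write $\operatorname{Hom}$ for derived hom complexes. A complex is *discrete* if it lies in degree $0$, and *connective* if it lies in cohomological degrees $\le0$.

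For $V\in\mathbf C$, the category $V^G$ of equivariant objects is linear over $D^b(H)$. Passing to the root of unity is the lax symmetric monoidal functor
$$V^t=V^G\otimes_{D^b(H)}\operatorname{stmod}H .$$
Here $K_0(\operatorname{stmod}H)=\mathbb O_p$ [Kh].

Let $\mathcal U$ be the $\mathbf C$-enriched category with object set $\Lambda$ whose hom from $\lambda$ to $\mu$ consists of the perfect modules over the words with $|X|=\lambda-\mu$.

**Definition 2.1.** A *$p$-DG 2-representation* is a left $\mathcal U$-module in $\mathbf C$. We write $\mathbf R$ for their $\infty$-category.

Colimit-preserving $\mathbf C$-linear functors $\mathbf R^{\otimes m}\to\mathbf R$ correspond to *multimodules*, which have one left and $m$ right actions of $\mathcal U$ [HA, §4.8.4; Hi]. Composition is the relative tensor product. The weights affect only the $G$-action, and we often suppress them.

Let $\psi$ be the anti-involution of $U$ fixing the generators. It extends to an equivalence from $\mathcal U$ to its hom-wise opposite by
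$$F_i1_\lambda\longmapsto F_i\langle-\lambda_i\rangle1_\lambda.\tag{2.2}$$
Indeed, these twists preserve degrees and replace $\partial\tau$ by $\partial\tau+c_{ij}(x_1\tau-\tau x_1)=\psi(\partial\tau)$. The *dual* $V^\dagger$ of a module or multimodule is $V^{op}$, with the actions transported along (2.2). Duality commutes with relative tensor products.

### 2.3. Two lemmas on derived functors

The first lemma lets us build coherent structures by ordinary category theory. Suppose that each $p$-DG category in sight has a chosen class of *good* objects, consisting of discrete perfect modules and containing the representables.

**Lemma 2.2.** *The functor $H^0$ identifies, compatibly with composition:*

1. *the maps $\operatorname{Perf}\mathsf A_1\boxtimes\dots\boxtimes\operatorname{Perf}\mathsf A_n\to\operatorname{Perf}\mathsf B$ that preserve good objects;*
2. *the right exact functors with $p$-DG kernels that preserve good objects and have no higher derived functors on them.*

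*In particular, actions and balanced equivariant functors of the second kind lift uniquely to $\mathbf C$.*

*Proof.* The maps in (1) are closed under composition. Their kernels are discrete, and so form an ordinary groupoid. Finally, $H^0$ respects composition of connective kernels. ∎

To check the vanishing in (2) we use the long exact sequence. If $0\to M'\to M\to M''\to0$ stays exact under a right exact functor, and $M'$ and $M$ are acyclic for it, then so is $M''$.

In the second lemma $G$ is forgotten, and coends over $U$ are derived. In our applications one factor of the coend is always projective. We write $mw$ for the image of $(m,w)$ in $\mathcal M\otimes_{\mathcal U}W$.

**Lemma 2.3.** *Let $\mathcal M$ be a right $\mathcal U$-module and $m\in\mathcal M$. Suppose that composition*
$$\textstyle\int^D\operatorname{Hom}(mD,m')\otimes U(Y,DY')\to\operatorname{Hom}(mY,m'Y')$$
*is invertible for all $Y,Y'$ and all $m'$ in a set generating $\mathcal M$ as a module. Then for every left module $W$ and every $m'\in\mathcal M$,*
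$$\operatorname{Hom}(mw,m'w')\simeq\textstyle\int^D\operatorname{Hom}(mD,m')\otimes\operatorname{Hom}(w,Dw').$$
*The mirror statement holds for left modules.*

*Proof.* Pass to Ind-completions. The module map $Y\mapsto mY$ has a continuous right adjoint, and the hypothesis says that this adjoint is a module map. The adjunction is therefore preserved by $-\otimes_{\mathcal U}W$, which gives the formula. ∎

## 3. An unbiased presentation of binary maps

### 3.1. Lax objects

Let $\mathsf M$ be a cocomplete $k$-linear category with commuting left and right actions of $U$ by cocontinuous functors. A *lax object* is an object $\Phi$ with maps $\pi_Y\colon\Phi Y\to Y\Phi$, natural in $Y$, such that $\pi_1=1$ and $\pi_{YY'}=Y\pi_{Y'}\circ\pi_YY'$. Reversing the maps gives an *oplax* structure. In the $p$-DG setting, a lax object has *weight $\lambda$* if each $\pi_{F_i}$ has type $\lambda_i$.

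Let $b_Z\colon Z\Phi\to Z*\Phi$ be the joint cokernel of the maps
$$z\Phi\circ Z_0\pi_F,\qquad z\in U(Z_0F,Z).\tag{3.1}$$
In particular, $F*\Phi=\operatorname{coker}\pi_F$.

**Proposition 3.1.** *The maps $Yb_Z\circ c_{Z,Y}\Phi\circ Z\pi_Y$ descend to a lax structure on $Z*\Phi$. This defines a left action of $U$ on the category $\operatorname{Lax}\mathsf M$ of lax objects, which is preserved by cocontinuous bimodule functors. If $\Phi$ has weight $\lambda$, then $Z*\Phi$ has weight $\lambda-|Z|$.*

*Proof.* For $Y,Y'$ of equal length, let $J\subseteq U(ZY,Y'Z')$ be spanned over the dots by the $\tau_w$ having a strand from $Y$ to $Z'$. Every other permutation has length at least that of $c$. The description of correction terms in Section 2.1 therefore shows that $c$ is natural in $Z$ and $Y$ modulo $J$.

Choosing minimal double coset representatives, we see that $J$ is spanned by composites $Y'z\circ gF\circ Zy$, with $y\colon Y\to Y_0F$ and $z\colon Z_0F\to Z'$. Compose such an element with $Z\pi_Y$. We can move $y$ through $\pi$ by naturality, and $g$ past the last factor $\pi_F$ by interchange. What remains factors through $Y'$ applied to a map (3.1). Hence
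$$Y'b_{Z'}\circ J\Phi\circ Z\pi_Y=0.\tag{3.2}$$
So the maps in the statement are natural in $Y$ and $Z$. They kill (3.1) by this naturality and the equation $c_{F,Y}\Phi\circ\pi_{FY}=\pi_{YF}\circ\Phi c_{F,Y}$. They are multiplicative in $Y$ because $c$ is.

Next, $F*(Z*\Phi)$ is the quotient of $FZ\Phi$ by the relations of $F(Z*\Phi)$ and by $c_{Z,F}\Phi\circ Z\pi_F$. These are among the relations of $(FZ)*\Phi$. Conversely, each element of $U(Z_0F',FZ)$ is congruent modulo $J$ to a sum of terms $c_{Z,F}\circ zy$. By (3.2), the two quotients coincide. Their lax structures agree because $c$ is multiplicative in $Z$. Induction gives $Z'*(Z*\Phi)=(Z'Z)*\Phi$ as quotients of $Z'Z\Phi$, from which the axioms of an action follow. Only colimits were used, so cocontinuous bimodule functors preserve the construction.

The relations (3.1) are stable under $\partial$. For the weight it suffices to take $Z=F_j$. By (2.1) and (3.2), the map $F_ib\circ\tau\Phi\circ F_j\pi_{F_i}$ has type $\lambda_i-c_{ij}$. ∎

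### 3.2. The tensor product

Let $P$ be the $U$-bimodule category freely generated by a lax object $\Phi$; compare the double of [PS]. Its objects are the $X\Phi Y$, and
$$P(X\Phi Y,X'\Phi Y')=\textstyle\int^CU(XC,X')\otimes U(Y,CY').\tag{3.3}$$
Thus $\operatorname{Lax}\mathsf M$ is the category of cocontinuous bimodule functors $\operatorname{Mod}P\to\mathsf M$. We refer to this as *closedness*. Let $P_\lambda$ be $P$ with the $p$-DG structure in which $\Phi$ has weight $\lambda$.

By closedness, $Z*\Phi$ determines a bimodule endofunctor $-\bullet Z$ of $\operatorname{Mod}P$. By Proposition 3.1 these functors form a second right action, with $(X\Phi Y)\bullet Z=X(Z*\Phi)Y$.

**Lemma 3.2.** *The value of $X'(Z'*\Phi)Y'$ at $X\Phi Y$ is free over the dots on those $\tau_w$ in which the strands ending in $Z'$ start in $X$ and the strands ending in $Y'$ start in $Y$. It is projective as a functor of $Y$. The following sequences are exact:*
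$$0\to X(Z*\Phi)FY\xrightarrow{\pi}XF(Z*\Phi)Y\xrightarrow{b}X((FZ)*\Phi)Y\to0.\tag{3.4}$$

The proof is in Appendix A.1. Call the modules $X(Z*\Phi)Y$ good. By (3.4) and induction on $Z$, they are perfect and acyclic for all three actions. Lemma 2.2 therefore makes the categories $\mathcal P_{\lambda,\mu}=\operatorname{Perf}P_\lambda$ into a multimodule $\mathcal P$. Here $\lambda$ is the weight for the action $\bullet$, and $\mu$ is the weight for the original right action. For the left action, $\Phi$ has weight $\lambda+\mu$.

**Definition 3.3.** The *tensor product* of $V,W\in\mathbf R$ is
$$V\otimes W=\mathcal P\otimes_{\mathcal U\boxtimes\mathcal U}(V\boxtimes W),$$
where $V$ is attached along $\bullet$. We write $v\otimes w$ for the image of $(\Phi,v,w)$.

So $\mathcal P=\mathcal U\otimes\mathcal U$. If $v$ has weight $\lambda$, then (3.4) gives a triangle of invariant maps
$$v\otimes F_i\langle\lambda_i\rangle w\xrightarrow{\,a\,}F_i(v\otimes w)\xrightarrow{\,b\,}F_iv\otimes w.\tag{3.5}$$
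This lifts the coproduct $\Delta(f_i)=f_i\otimes1+K_i\otimes f_i$.

**Lemma 3.4.** *For every $m\in\mathcal P$, composition gives an equivalence*
$$\textstyle\int^CU(CZ,Z')\otimes\operatorname{Hom}(m,X'(C*\Phi))\simeq\operatorname{Hom}(m\bullet Z,X'(Z'*\Phi)).$$

The proof is in Appendix A.2. With Lemma 3.2, it yields the special cases
$$\operatorname{Hom}(X(Z*\Phi),X'(Z'*\Phi))=\textstyle\int^CU(X,X'C)\otimes U(CZ,Z'),\tag{3.6}$$
$$\operatorname{Hom}((Z*\Phi)Y,X'(Z'*\Phi))=U(Z,Z')\otimes U(Y,X').\tag{3.7}$$

**Corollary 3.5.** *Let $V,W$ be left modules and $\mathcal M$ a right module.*

1. *In $\mathcal U\otimes W$, for $M\in\mathcal P$, we have $\operatorname{Hom}(X\Phi w,Mw')=\int^CM(X\Phi C)\otimes\operatorname{Hom}(w,Cw')$.*
2. *In $\mathcal M\otimes_{\mathcal U}\mathcal P$, we have $\operatorname{Hom}(m(Z*\Phi),m'(Z'*\Phi))=\int^C\operatorname{Hom}(m,m'C)\otimes U(CZ,Z')$.*
3. *In $V\otimes\mathcal U$, we have $\operatorname{Hom}(v\otimes Y,X(v'\otimes1))=\operatorname{Hom}(v,v')\otimes U(Y,X)$.*

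*Proof.* By (3.4), the objects $X(Z*\Phi)$ generate $\mathcal P$. Apply Lemma 2.3 to the three actions, with $m$ equal to $X\Phi$, $Z*\Phi$ and $\Phi Y$ respectively. Its hypotheses are (3.3), (3.6) and (3.7). ∎

### 3.3. Unbiased binary maps and duality

The definition of $\mathcal P$ favours one of its right actions. We now remove this bias. Suppose that $\mathsf M$ has a further right action $\bullet$ commuting with the other two.

**Definition 3.6.** An *unbiased binary map* in $\mathsf M$ is an object $\Theta$ with a lax structure $a_Y\colon\Theta Y\to Y\Theta$ and an oplax structure $b_Z\colon Z\Theta\to\Theta\bullet Z$, such that for all letters $F,F'$:

1. $b_F$ is a cokernel of $a_F$;
2. $(a_{F'}\bullet F)\circ b_FF'=F'b_F\circ\tau\Theta\circ Fa_{F'}$.

In the $p$-DG setting $\Theta$ is a family $\Theta_{\lambda,\mu}$, and we require $a$ to have weight $\lambda$ and $b$ to be invariant.

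**Proposition 3.7.** *Unbiased binary maps correspond to cocontinuous functors $\operatorname{Mod}P\to\mathsf M$ preserving all three actions.*

*Proof.* The object $\Phi$ is an unbiased binary map by construction, and hence so is its image. Conversely, conditions (1) and (2) say that $b_F$ induces an isomorphism of lax objects $F*\Theta\cong\Theta\bullet F$. Since $-\bullet Z$ preserves $*$, induction gives
$$(FZ)*\Theta\cong F*(\Theta\bullet Z)\cong(F*\Theta)\bullet Z\cong\Theta\bullet FZ.$$
These isomorphisms are induced by $b$, so they are natural and multiplicative. By closedness they make the functor classifying $(\Theta,a)$ preserve $\bullet$. The two constructions are inverse. ∎

**Proposition 3.8.** *There is an equivalence $\mathcal P^\dagger\simeq\mathcal P$ which fixes $\Phi$ and exchanges the two right actions, as well as the maps $a$ and $b$. Hence $(V\otimes W)^\dagger\simeq W^\dagger\otimes V^\dagger$.*

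*Proof.* In $\mathcal P^\dagger_{\lambda,\mu}$, the map $b$ is lax and $a$ is oplax. After the twists (2.2), the type of $b$ is $-\lambda_i+(\lambda_i+\mu_i)=\mu_i$. The type of $a$ is $\lambda_i-(\lambda_i+\mu_i)+\mu_i=0$.

Comparing (3.6) with (3.3), we see that the generators $X(Z*\Phi)$ form a copy of $P_\mu$ in $\mathcal P^\dagger_{\lambda,\mu}$. This category is therefore $\operatorname{Perf}P_\mu$. By Lemma 3.4 every $X(Z*\Phi)Y$ becomes a discrete $P_\mu$-module, so Lemma 2.2 applies to the three actions.

The reversed triangle (3.5) gives condition (1) of Definition 3.6, and condition (2) is self-dual. Proposition 3.7 now identifies the three actions with those of $\mathcal P$. ∎

## 4. Constructing the associator and the braidings

### 4.1. The associator

In $\mathcal U\otimes(\mathcal U\otimes\mathcal U)$, write $\Psi$ and $\Phi$ for the generators of the outer and inner copies of $\mathcal P$. By Corollary 3.5(1), the objects $X\Psi Y\Phi Y'$ have discrete homs. They form a $p$-DG category $P^{(2)}$, and $\mathcal U\otimes(\mathcal U\otimes\mathcal U)=\operatorname{Perf}P^{(2)}$.

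The same formula and the projectivity in Lemma 3.2 show that a product $MN$ of good objects is discrete. We call the iterated extensions of such products good. All of this applies equally to longer right-bracketed products.

**Proposition 4.1.** *There is a map of multimodules $\alpha\colon(\mathcal U\otimes\mathcal U)\otimes\mathcal U\to\mathcal U\otimes(\mathcal U\otimes\mathcal U)$ sending the outer generator to the composite lax object $\Psi\Phi$.*

*Proof.* Let $\mathsf M=\operatorname{Lax}(\operatorname{Mod}P^{(2)})$. It has the left action $*$ and the two actions $\bullet$ on $\Phi$ and on $\Psi$. Consider the maps
$$a\colon\Psi(Y*\Phi)\to Y*(\Psi\Phi),\qquad b\colon Z*(\Psi\Phi)\to(Z*\Psi)\Phi$$
induced by $\pi^\Psi_Y\Phi$ and by the identity of $Z\Psi\Phi$. They respect the relations (3.1) and the lax structures, by naturality of $\pi^\Psi$ and the formula $\pi^{\Psi\Phi}=\pi^\Psi\Phi\circ\Psi\pi^\Phi$.

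Condition (1) of Definition 3.6 is the sequence of cokernels of this composite. Both sides of condition (2) are induced by $\tau\Psi\Phi\circ F\pi^\Psi\Phi$. Moreover, $a$ has the weight of $\Psi$ and $b$ is invariant. Proposition 3.7 and closedness give a balanced functor, preserving the four remaining actions, with
$$\big(X(Z*\Phi)Y,\;X'(Z'*\Phi)Y'\big)\longmapsto X\Big((ZX')*\big((Z'*\Psi)(Y'*\Phi)\big)\Big)Y.$$

It remains to check the hypotheses of Lemma 2.2. Let $\mathcal S$ be the class of iterated extensions of lax objects $\Psi'\Phi'$, where $\Psi'=Z'*\Psi$ and $\Phi'=Y'*\Phi$. On $\Psi'\Phi'$, the map $\pi_F$ is a composite of two monomorphisms. We therefore have an exact sequence
$$0\to\Psi'(F*\Phi')\xrightarrow{a}F*(\Psi'\Phi')\xrightarrow{b}(F*\Psi')\Phi'\to0.\tag{4.1}$$
By the snake lemma, $\pi_F$ is monic throughout $\mathcal S$, and $F*-$ preserves $\mathcal S$ and its short exact sequences. So our functor has good values and preserves the sequences (3.4) in each variable. Induction on $Z$ and $Z'$ gives the acyclicity. ∎

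**Proposition 4.2.** *The map $\alpha$ is an equivalence.*

*Proof.* The source is generated by the pairs $(X\Phi Y,Z*\Phi)$. Their images $X(Z*\Psi)\Phi Y$ generate the target. By Corollary 3.5(2), the hom between two such pairs is
$$\textstyle\int^C\operatorname{Hom}(X\Phi Y,X'(C*\Phi)Y')\otimes U(CZ,Z').$$

In the target, composition gives
$$\operatorname{Hom}(M\Phi Y,M'\Phi Y')\simeq\textstyle\int^D\operatorname{Hom}(MD,M')\otimes U(Y,DY').$$
For representable $M,M'$ this follows from Corollary 3.5(1) and (3.3), and exactness extends it to all of $\mathcal P$. By Lemma 3.4, the hom between the images is thus
$$\textstyle\int^{C,D}\operatorname{Hom}(X\Psi D,X'(C*\Psi))\otimes U(Y,DY')\otimes U(CZ,Z').$$

In both formulas $U(CZ,Z')$ enters through the first right action, which $\alpha$ preserves. So we may assume $Z=1$. Both sides are then the quotient of $P(X\Phi Y,X'Z'\Phi Y')$ by the relations (3.1), and $\alpha$ commutes with the quotient maps. ∎

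### 4.2. The red strand

Fix a dominant weight $\lambda$. The cyclotomic category $L$ is the left $U$-module generated by an object $v_\lambda$ of weight $\lambda$, subject to $x^{\lambda_i}=0$ on $F_iv_\lambda$. Put $\mathbb L(\lambda)=\operatorname{Perf}L$.

Webster's category $\widetilde T_\lambda$ [We, §4], in mirror image, is the $U$-bimodule generated by an object $r$, the *red strand*. It has a lax structure $\pi$ and an oplax structure $\rho$, subject to $\pi\rho=x^{\lambda_i}r$, $\rho\pi=rx^{\lambda_i}$ and
$$F_i\rho\circ\tau r\circ F_j\pi-\pi F_j\circ r\tau\circ\rho F_i=\delta_{ij}\textstyle\sum_{m+n=\lambda_i-1}x^mrx^n.$$
Webster's basis theorem says that its homs are free over the dots on diagrams with the fewest crossings, one for each permutation of the black strands.

Give $\pi$ and $\rho$ degree $\lambda_i$, and put $\partial\pi=\lambda_ix\pi$ and $\partial\rho=0$. To see that this is well defined, use the faithful functor to $U$ with $\pi\mapsto1$ and $\rho\mapsto x^{\lambda_i}$, and twist each $F_i$ to the right of $r$ by $\lambda_i$. Let $\mathcal T$ be the $\mathcal U$-bimodule $\operatorname{Perf}\widetilde T_\lambda$, and put $S(Z)=Z*r$.

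**Lemma 4.3.** *Let $m\in\mathcal T$ and $S=S(Z)$.*

1. *Both actions on $\operatorname{Mod}\widetilde T_\lambda$ are exact, and so is $0\to SF\to FS\to S(FZ)\to0$.*
2. *Composition, using the lax structure of $S$ in the second case, gives equivalences*
$$\textstyle\int^CU(CY,Y')\otimes\operatorname{Hom}(m,SC)\simeq\operatorname{Hom}(mY,SY'),$$
$$\textstyle\int^CU(CY,X)\otimes\operatorname{Hom}(m,CS)\simeq\operatorname{Hom}(mY,XS).$$
3. *We have $\operatorname{Hom}(mF,S)=0=\operatorname{Hom}(S,Fm)$, and $\operatorname{Hom}(S(Z'),S)=\operatorname{Hom}(Z'r,S)=L(Z'v_\lambda,Zv_\lambda)$.*

The proof is in Appendix A.3.

**Proposition 4.4.** *There is a bimodule equivalence $\gamma\colon\mathbb L(\lambda)\otimes\mathcal U\to\mathcal T$ sending $v_\lambda\otimes1$ to $r$ and $a$ to $\pi$.*

*Proof.* The lax object $r$ has weight $\lambda$, and $x^{\lambda_i}=\pi\rho$ vanishes on $F_i*r$. So $Zv_\lambda\mapsto S(Z)$ is a module functor from $L$ to lax objects. Closedness turns it into a balanced functor, which lifts to $\gamma$ by Lemmas 4.3(1) and 2.2. Its image contains the generators $XrY$.

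By (3.5), the source is generated by the objects $Zv_\lambda\otimes Y$, and also by the objects $X(Z'v_\lambda\otimes1)$. Parts (2) and (3) of Lemma 4.3 give
$$\operatorname{Hom}(S(Z)Y,XS(Z'))=L(Zv_\lambda,Z'v_\lambda)\otimes U(Y,X).$$
This is the same composition map as in Corollary 3.5(3), so $\gamma$ is fully faithful. ∎

### 4.3. The braidings

The presentation of $\widetilde T_\lambda$ is unchanged when we apply $\psi$ and exchange $\pi$ with $\rho$. This gives an equivalence $\mathcal T\simeq\mathcal T^\dagger$ with $r1_\mu\mapsto q^{(\lambda,\mu)}r1_\mu$. Indeed, the twists (2.2) exchange the formulas for $\partial\pi$ and $\partial\rho$. They change the degrees to $0$ and $2\lambda_i$, and the shift restores both to $\lambda_i$. Similarly, $\mathbb L(\lambda)^\dagger\simeq\mathbb L(\lambda)$.

Using Proposition 3.8, we define the bimodule equivalence
$$\beta\colon\ \mathcal U\otimes\mathbb L(\lambda)\simeq(\mathbb L(\lambda)\otimes\mathcal U)^\dagger\xrightarrow{\gamma^\dagger}\mathcal T^\dagger\simeq\mathcal T\xrightarrow{\gamma^{-1}}\mathbb L(\lambda)\otimes\mathcal U.$$
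It induces natural equivalences $\beta_W\colon W\otimes\mathbb L(\lambda)\to\mathbb L(\lambda)\otimes W$. For $w$ of weight $\mu$,
$$\beta_W(w\otimes v_\lambda)=q^{(\lambda,\mu)}\,v_\lambda\otimes w.\tag{4.2}$$
The map $b$ of $w\otimes v_\lambda$ corresponds to $\rho$, while the map $a$ of $v_\lambda\otimes w$ corresponds to $\pi$. Hence
$$\beta(b)\circ a=x^{\lambda_i}.\tag{4.3}$$

For dominant weights $\underline\lambda=(\lambda^1,\dots,\lambda^m)$, Webster's tensor product algebra is the ordinary tensor product
$$T^{\underline\lambda}=\widetilde T_{\lambda^1}\otimes_U\dots\otimes_U\widetilde T_{\lambda^m}\otimes_Uk.$$
It consists of diagrams with $m$ red strands, modulo those with a black strand at the far right.

**Proposition 4.5.** *Let $\mathsf W$ be a weight-graded $p$-DG category on which $U$ acts by $p$-DG functors. Then*
$$\mathbb L(\lambda)\otimes\operatorname{Perf}\mathsf W\simeq\operatorname{Perf}(\widetilde T_\lambda\otimes_U\mathsf W),$$
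*and $Zv_\lambda\otimes w$ is discrete whenever $w$ is. In particular, $\mathbb L(\lambda^1)\otimes\dots\otimes\mathbb L(\lambda^m)\simeq\operatorname{Perf}T^{\underline\lambda}$.*

*Proof.* Let $\Xi(Z)\in\mathcal T$ be the dual of $S(Z)$. Dualising Lemma 4.3 gives $\operatorname{Hom}(\Xi(Z),mF)=0$ and triangles $\Xi(FZ)\to F\Xi(Z)\to\Xi(Z)F$. In particular, the cone of $\Xi(Z)\to Zr$ is built from objects $mF$. Lemma 4.3 now gives
$$\operatorname{Hom}(\Xi(Z)Y,S(Z')Y')=L(Zv_\lambda,Z'v_\lambda)\otimes U(Y,Y').$$
By Lemma 2.3, for every left module $W$,
$$\operatorname{Hom}(\Xi(Z)w,S(Z')w')=L(Zv_\lambda,Z'v_\lambda)\otimes\operatorname{Hom}(w,w').\tag{4.4}$$

Each $Xr$ is an iterated extension of objects $\Xi(Z)Y$, and also of objects $S(Z')Y'$. So the generators $Xrw$, for $w\in\mathsf W$, have discrete homs to each other. They also have discrete homs to $S(Z)w'$ for discrete $w'$.

By Lemma 2.2, functors from the category of these generators to an ordinary category correspond to balanced functors on $\widetilde T_\lambda\times\mathsf W$. That category is therefore $\widetilde T_\lambda\otimes_U\mathsf W$. The last claim follows by induction, since $T^{(\lambda)}=L$. ∎

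## 5. Verifying the axioms for a braided monoidal structure

### 5.1. Reduction to one black strand

Let $V$ be the bimodule $\mathcal U$ or the module $\mathbb L(\lambda)$. Every tensor product of $V$ with copies of $\mathcal U$ has a *base object* $\Theta$ for each choice of weights, namely the tensor product of the objects $1$ and $v_\lambda$. Its images under the actions are its *translates*. A map is *pointed* if it is equipped with isomorphisms between the base objects, and a 2-cell is pointed if it respects them. The maps $\alpha$ and $\beta$ are pointed. For $\beta$, we absorb the shifts (4.2), which are additive in $\mu$, into the base objects.

Let $B=(\cdots(V\otimes\mathcal U)\otimes\cdots)\otimes\mathcal U$, with $n$ copies of $\mathcal U$ acting by $\bullet_1,\dots,\bullet_n$. Let $B'$ be the right-bracketed product. By Section 4, $B'=\operatorname{Perf}\mathsf B$ for a $p$-DG category $\mathsf B$. Let $g_0\colon B\to B'$ be a composite of associators.

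The *flag* of a pointed map $g\colon B\to B'$ consists of the maps
$$y_n\colon\Theta\bullet_nF\to F\Theta,\qquad y_j\colon\Theta\bullet_jF\to\operatorname{coker}y_{j+1}\quad(j<n)$$
obtained by applying $H^0g$ to the maps $a$. When $V=\mathcal U$, it also includes the isomorphism $\operatorname{coker}y_1\cong\Theta\bullet_0F$ given by $b$.

**Lemma 5.1.** *The space of 2-cells $g\to g_0$ is discrete, and a 2-cell is determined by its values on base objects. If $g$ and $g_0$ have the same flag, there is a unique pointed isomorphism $g\cong g_0$.*

*Proof.* Consider the objects of $B$ that are products of good objects. By (3.5), they are iterated extensions of tensor products of representables. So $g_0$ sends them to discrete objects. They are also obtained from translates of $\Theta$ by taking cones, so $g$ sends them to connective objects.

The space of 2-cells is a limit, over the bar construction, of mapping spaces from connective kernels to discrete ones. It is therefore the set of invariant 2-cells $H^0g\to H^0g_0$.

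Applying closedness $n$ times, we can regard $H^0g$ as a bimodule functor from $U$, or a module functor from $L$, to $\operatorname{Lax}^n(\operatorname{Mod}\mathsf B)$. Lax structures are determined by their values at letters. So this functor is determined by $\Theta$ and the flag, and a 2-cell is a map on $\Theta$ compatible with the flags.

If the flags agree, the identity of $\Theta$ is such a map. The resulting 2-cell is invariant, since all values of the two functors are invariant quotients of translates. It is invertible, since the translates generate $B$. ∎

In particular, the component of $B$ in the space of multimodules is a 2-type, and parallel pointed isomorphisms between pointed equivalences are equal.

### 5.2. The pentagon and the hexagon

**Proposition 5.2.** *The two sides of the pentagon for $\alpha$ are related by a pointed isomorphism.*

*Proof.* In $\operatorname{Mod}P^{(2)}$, the subquotients of the filtration
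$$0\subset\Psi\Phi F\subset\Psi F\Phi\subset F\Psi\Phi$$
form four short exact sequences. Two are the sequences (3.5) for the right bracketing. By construction, $\alpha$ sends the sequences (3.5) for the left bracketing to the other two.

Now take any bracketing of four copies of $\mathcal U$, with a pointed map to $B'$. The terms of its three sequences (3.5) go to extensions of the objects $\Theta\bullet_jF$, which are discrete. These sequences thus determine a filtration of $F\Theta$ whose quotients are identified with the $\Theta\bullet_jF$.

By the first paragraph, precomposing with an edge of the pentagon changes neither the filtration nor the identifications. The two sides therefore have the same flag, and Lemma 5.1 applies. ∎

**Proposition 5.3.** *With associators inserted, there is a pointed isomorphism*
$$(\beta\otimes\mathcal U)\circ(\mathcal U\otimes\beta)\cong\beta_{\mathcal U\otimes\mathcal U}.$$

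*Proof.* Take $V=\mathbb L(\lambda)$ and $n=2$. Let $g\colon B\to B'$ go backwards along the long side of the hexagon and then along $\beta_{\mathcal U\otimes\mathcal U}$. We must show that $g$ has the same flag as $\alpha$.

Fix $F=F_i$, put $f=x^{\lambda_i}$, and transport everything to $B'$ along the factors of $g$. The structure maps of $(\mathcal U\otimes\mathcal U)\otimes V$ become
$$\rho\colon Fr\Phi\to rF\Phi,\qquad r\Phi F\xrightarrow{\iota}rF\Phi\xrightarrow{\kappa}r(F*\Phi).$$
Let $N$ and $Q$ be the images of $1\otimes F(1\otimes v_\lambda)$ and $F(1\otimes v_\lambda)\otimes1$. The four steps of the long side give the following, in order.

1. The composite $N\to Fr\Phi\xrightarrow{\rho}rF\Phi$ equals $N\xrightarrow{b}r\Phi F\xrightarrow{\iota}rF\Phi$, and the outer map $b$ is $\kappa\rho$.
2. There is a map $a\colon r\Phi F\to N$ with $ba=f$, by (4.3).
3. The map $y_2$ is $r\Phi F\to N\to Fr\Phi$. Its cone is $Q$, and $\kappa\rho$ factors through $b'\colon Q\to r(F*\Phi)$.
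4. We have $b'y_1=f$, again by (4.3).

By (4.4), there are no maps from objects $rw$ to $S(F)\Phi$, the cone of $\pi$. So $y_2=\pi\iota\,u$ for some $u\in k[x]$. Steps (1) to (3) give $\rho y_2=\iota f$. Since $\rho\pi=f$, we get $u=1$.

It follows that $\pi$ induces a map $\bar\pi\colon r(F*\Phi)\to Q$ with cone $S(F)\Phi$, and $b'\bar\pi=f$. As before, $y_1=\bar\pi u'$ with $u'\in\operatorname{End}(F*\Phi)=k[x]$. Step (4) gives $u'=1$. The flag of $g$ is thus $(\pi\iota,\bar\pi)$, which is that of $\alpha$. ∎

### 5.3. The braided monoidal structure at a root of unity

**Theorem 5.4.** *The tensor product extends to a $\mathbf C$-linear monoidal structure on $\mathbf R$. Its unit is $\mathbf 1=\operatorname{Perf}k$, placed in weight $0$.*

*Proof.* A non-unital associative structure is built by filling Stasheff's polytopes $K_m$, of dimension $m-2$, in the spaces of multimodules [HA, §4.1.6]. The associator fills $K_3$, and Proposition 5.2 fills $K_4$.

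Filling $K_5$ requires an equation between two pastings of pentagons and interchange isomorphisms. Both are pointed, so Lemma 5.1 gives the equation. For $m\ge6$ there is no obstruction, because the relevant components are 2-types.

By Corollary 3.5(1), $X\mapsto X(1\otimes k)$ is an equivalence $\mathcal U\to\mathcal U\otimes\mathbf 1$. The maps $b$ are invertible there, so it is an equivalence of bimodules. Proposition 3.8 then gives $\mathbf 1\otimes\mathcal U\simeq\mathcal U$. Thus $\mathbf 1$ is a quasi-unit, and a non-unital algebra with a quasi-unit extends to a unital one [HA, §5.4.3]. ∎

**Theorem 5.5.** *Each $\mathbb L(\lambda)$ lifts to the Drinfeld centre of $\mathbf R$, with half-braiding $\beta$. Consequently, the $p$-DG Webster algebras $T^{\underline\lambda}$ are the objects of an $\mathbb E_2$-monoidal $(\infty,2)$-category linear over $\operatorname{stmod}H$. Braids coloured by dominant weights act coherently on the categories $(\operatorname{Perf}T^{\underline\lambda})^t$.*

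*Proof.* The centre is the $\mathbb E_2$-algebra of $\mathbf R$-bimodule endofunctors of $\mathbf R$ [HA, §5.3.1]. By the bar resolution, its space of objects is the limit of the semicosimplicial space $\operatorname{Map}(\mathbf R^{\otimes\bullet},\mathbf R)$. To give an object is thus to give compatible $n$-simplices in the spaces of multimodules.

For $n=0,1,2$ we take $\mathbb L(\lambda)$, $\beta$ and Proposition 5.3. The condition for $n=3$ is an equation between pointed isomorphisms, which holds by Lemma 5.1. The same lemma shows that there is no obstruction for $n\ge4$.

Take the full $\mathbf C$-enriched subcategory of the centre on the tensor products of the $\mathbb L(\lambda)$. Proposition 4.5 identifies their underlying 2-representations. Applying the lax symmetric monoidal functor $(-)^t$ to its hom-objects preserves the $\mathbb E_2$-structure [GH]. Finally, the $\mathbb E_2$-structure gives a functor from the groupoid of coloured braids to the centre. We compose it with the forgetful functor to $\mathbf C$ and with $(-)^t$. ∎

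For the last result, let $D^c(T,\partial)$ denote the compact derived category of a $p$-DG algebra in the sense of [Kh, Qi]. Let $V(\lambda)$ be the Weyl module over $\mathbb Z[q^{\pm1}]$.

**Theorem 5.6.** *Suppose that the Cartan matrix is of finite type and that $\lambda^1,\dots,\lambda^m$ are minuscule. Then $(\operatorname{Perf}T^{\underline\lambda})^t\simeq D^c(T^{\underline\lambda},\partial)$, and*
$$K_0\big(D^c(T^{\underline\lambda},\partial)\big)\cong\mathbb O_p\otimes V(\lambda^1)\otimes\dots\otimes V(\lambda^m),$$
*with $F_i$ acting as $f_i$. Coloured braids act coherently on these derived categories. On $K_0$ they act by the $R$-matrix, specialised to $\mathbb O_p$.*

*Proof.* By [KK], the category $L$ categorifies $V(\lambda)$, with hom dimensions given by the Shapovalov form. For minuscule $\lambda$ it is therefore equivalent to a disjoint union of copies of $k$, one for each weight. The symmetry $\psi$ puts all its homs in degree $0$.

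For any $W$, let $\mathcal V_n\subseteq\mathbb L(\lambda)\otimes W$ be generated by the $Zrw$ with $Z$ of length at most $n$. It is equally generated by the corresponding $\Xi(Z)w$, or by the $S(Z)w$. If $Z$ has length $n$, the cone of $\Xi(Z)w\to S(Z)w$ lies in $\mathcal V_{n-1}$. So (4.4) shows that
$$\operatorname{Hom}(Zv_\lambda\otimes w,Z'v_\lambda\otimes w')=L(Zv_\lambda,Z'v_\lambda)\otimes\operatorname{Hom}(w,w')$$
whenever $Z$ is no longer than $Z'$.

Put $\mathcal V=\operatorname{Perf}T^{\underline\lambda}$. By induction on $m$, the nonzero objects
$$s=Z_1v_{\lambda^1}\otimes\dots\otimes Z_mv_{\lambda^m},$$
one for each tuple of weights, form a finite full exceptional collection in $\mathcal V$. It is ordered lexicographically by the lengths of the $Z_j$. These objects are equivariant, so they give semiorthogonal decompositions of $\mathcal V^G$ into copies of $D^b(H)$, and of $\mathcal V^t$ into copies of $\operatorname{stmod}H$.

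Their classes are therefore a basis of $K_0(\mathcal V^G)$ over $\mathbb Z[q^{\pm1}]$, and of $K_0(\mathcal V^t)$ over $\mathbb O_p$. In particular, classes in $K_0(\mathcal V^G)$ can be computed after forgetting $\partial$. Then $F_i\langle n\rangle$ acts as $q^nF_i$, and (3.5) identifies the action with the iterated coproduct.

The maps $b$ give an invariant map from the representable $Z_1r\cdots Z_mr$ to $s$. Its fibre is generated by earlier members of the collection. By induction, the grading shifts of the representables generate $\mathcal V^G$. Hence $\mathcal V^G$ is the category of compact $T^{\underline\lambda}$-modules in $\operatorname{Ind}D^b(H)$. Its base change $\mathcal V^t$ is the category of compact modules in the stable category of $H$, which is $D^c(T^{\underline\lambda},\partial)$.

The braid action now comes from Theorem 5.5. On $K_0$, the map $\beta$ commutes with the $f_i$ and satisfies (4.2). The $R$-matrix braiding, with quasi-$R$-matrix in $U_q^-\otimes U_q^+$, has the same two properties. The vectors $w\otimes v_\lambda$ generate the tensor product under the $f_i$, so the two maps agree. ∎

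**Remark 5.7.** Dots vanish in $L$ for minuscule $\lambda$, so the proof still works if each representable is replaced by a twist of itself. The theorem thus holds whichever of the two red–black crossings is chosen to be killed by $\partial$. For $\mathfrak{sl}_2$ it gives a braid group action on every weight space of $V(1)^{\otimes m}$; the case of one black strand is the setting of [QS1].

## Appendix A. Calculations with bases

### A.1. Proof of Lemma 3.2

Sending $\pi$ to the identity maps (3.3) to $U(XY,X'Y')$. As a functor of $C$, the space $U(Y,CY')$ is free on the minimal coset representatives, decorated with dots on $Y'$. Their composites with basis elements of $U(XC,X')$ are reduced. So the map is triangular. Its image is spanned by the $\tau_w$ in which every strand ending in $Y'$ starts in $Y$.

Apply this to $P(X\Phi Y,X'Z'\Phi Y')$. The relations (3.1) lie in the span of those $\tau_w$ that also have a strand from $Y$ to $Z'$, which is a Bruhat-lower condition. Conversely, such a $w$ factors, with lengths adding, as a permutation of $Z'$ following one in which the last strand of $Z'$ starts in $Y$. So the relations span exactly this subspace, which gives the stated basis. The indexing set is stable under permuting the strands of $Y$, and projectivity follows.

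The first map of (3.4) sends $\tau_w$ to $c_{Z,F}\tau_w$. In $w$, the strands ending in $Z$ start to the left of $\Phi$, and the strand ending in $F$ starts to its right. These strands have not crossed, so the product is reduced. The map is therefore triangular and injective. Its cokernel is given by Proposition 3.1. ∎

### A.2. Proof of Lemma 3.4

By iteration we may assume $Z=F$, and by exactness $m=X\Phi Y$. Put $M=X'(Z'*\Phi)$. By (3.4), the right-hand side is the fibre of
$$M(XF\Phi Y)\to M(X\Phi FY).$$
By Lemma 3.2 this map is onto. Its kernel has a basis consisting of those $\tau_w$ in which the strand starting at $F$ ends in $Z'$.

A basis of the left-hand side consists of pairs $z\otimes\tau_u$. Here $z$ moves the last strand of $CF$ to some position of $Z'$, and $\tau_u$ is a basis element of $X'(C*\Phi)$ at $X\Phi Y$. By Proposition 3.1, this pair is sent to
$$X'z\circ\tau_uF\circ Xc_{F,Y}.$$
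The strand $F$ first crosses $Y$, and then crosses only strands starting in $X$. So this diagram is reduced. Each basis element of the kernel arises exactly once as a leading term, and the map is bijective. ∎

### A.3. Proof of Lemma 4.3

Let $m$ be an object and $M$ a module over $\widetilde T_\lambda$. The basis theorem gives
$$(XM)(m)=\bigoplus_\sigma U(\sigma,X)\otimes M(m\setminus\sigma),\qquad(MY)(m)=\bigoplus_\sigma M(m\setminus\sigma)\otimes U(\sigma,Y).\tag{A.1}$$
Here $\sigma$ runs over subwords of black strands, which are pulled to the far left or far right by a diagram with the fewest crossings. In particular, both actions are exact. The first formula holds for $P$ as well, with the same diagrams.

Every morphism $XrY\to Zr$ factors through $X\pi_Y$, and dually for $\rho$. So $S(Z)$ vanishes at $XrY$ for $Y\ne1$. Its value at $Xr$ is $U(X,Z)$ modulo the ideal generated by $\pi\rho$, which is $L(Xv_\lambda,Zv_\lambda)$.

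(1) We must show that $SF\to FS$ is injective at each $XrY$. By (A.1), both sides vanish if $Y$ has length at least $2$, and the map is bijective if $Y$ has length $1$. For $Y=1$ we obtain the map between the two modules induced from a cyclotomic projective by adding a strand on either side. It sends the generator to $c_{Z,F_i}\circ Zx^{\lambda_i}$. Kang and Kashiwara prove that this map is injective: up to reflection and $\psi$, it is the first map of their exact sequence $0\to\overline F_iM\to F_iM\to F_i^\Lambda M\to0$ [KK, §4].

(2) We may assume that $Y=F$ and that $m$ is representable. Evaluate (A.1) at $mF$. Since $S$ vanishes on objects ending in a black strand, only the $\sigma$ containing the last strand contribute. In both cases these are exactly the summands of the left-hand side, with the same diagrams.

(3) We have already seen that $\operatorname{Hom}(mF,S)=0$. By (1), the fibre of $Z'r\to S(Z')$ is built from objects $mF$, which gives the last formula.

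Finally, (1) shows that $S(Z)$ is the image of $Z*\Phi$ under derived induction along $P\to\widetilde T_\lambda$. The right adjoint of induction is restriction, which commutes with the left action by (A.1). It therefore suffices to show that $\operatorname{Hom}(Z*\Phi,FN)=0$ for every complex $N$ of $P$-modules. For the generators $N=X'(Z'*\Phi)$, this is (3.7) with $Y=1$. ∎
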